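\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\Haus}{\mathcal H^{n-1}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}

\numberwithin{equation}{section}
\allowdisplaybreaks
\begin{document}

\title{Sharp Willmore inequality for the fractional mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in every dimension and for every order $0<s<1$, balls are the unique minimizers of the scale-invariant fractional Willmore energy among all bounded smooth sets, convex or not.
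\end{abstract}


\section{Main result}

Let $n\geq2$ and let $E\subset\R^n$ be a nonempty bounded open set with smooth boundary. If $H$ denotes the average of the principal curvatures of $\partial E$, then the Willmore inequality says that
\begin{equation}\label{eq:classical}
 \int_{\partial E}|H|^{n-1}\dd\Haus\geq|\Sph| \,.
\end{equation}
It goes back to \cite{Fenchel} for $n=2$, to \cite{Willmore} for $n=3$ and to \cite{Chen} in general. Equality holds for all convex sets if $n=2$, and only for balls if $n\geq3$.

The nonlocal counterpart of $H$ is the fractional mean curvature of order $s\in(0,1)$,
\[
 H_s^E(x):=\mathrm{p.v.}\int_{\R^n}\frac{\mathbf1_{E^c}(z)-\mathbf1_E(z)}{|x-z|^{n+s}}\dd z \,,
 \qquad x\in\partial E \,,
\]
which is the first variation of the fractional perimeter \cite{CRS}. It is finite and continuous when $E$ is of class $C^{1,\alpha}$ with $\alpha>s$. For a ball of radius $R$ it equals $c_sR^{-s}$, where $c_s>0$ depends only on $n$ and $s$. Blatt, Giacomin, Scheuer and Schikorra \cite{BGSS} introduced the fractional Willmore energies $\int_{\partial E}|H_s^E|^p\dd\Haus$. The scale-invariant one among them has $p=(n-1)/s$, and we determine its minimum.

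\begin{theorem}\label{thm:main}
Let $n\geq2$ and $0<s<\alpha\leq1$. For every nonempty bounded open set $E\subset\R^n$ of class $C^{1,\alpha}$,
\begin{equation}\label{eq:main}
 \int_{\partial E}\big(H_s^E\big)_+^{(n-1)/s}\dd\Haus\geq c_s^{(n-1)/s}\,|\Sph| \,,
\end{equation}
and the inequality is strict unless $E$ is a ball.
\end{theorem}

By H\"older's inequality, it follows that for every $p\geq(n-1)/s$ balls are the unique minimizers of $\int_{\partial E}|H_s^E|^p\dd\Haus$ among sets of given perimeter. It also follows that a set with $H_s^E\leq c_s$ has at least the perimeter of the unit ball, which is a nonlocal version of a principle of Almgren \cite{Almgren}. In Subsection~\ref{sec:additional} we treat a range of smaller exponents, with the volume prescribed.

Theorem \ref{thm:main} thus solves the minimization problem for the fractional Willmore energies in the critical and in all subcritical cases. The earlier results that we are aware of require convexity. Giacomin and Schikorra \cite{GS} proved that the critical energy has a minimizer among convex planar curves, and recently D\"ohrer and Dohmen \cite[Section 6]{DD} showed that circles are minimizers in this class. For convex sets in higher dimensions, \eqref{eq:main} with a non-sharp constant follows from the work of Cabr\'e, Cozzi and Csat\'o \cite{CCC} on the fractional Michael--Simon inequality. That inequality can fail without convexity, as Julin and Palatucci \cite{JP} have just discovered.

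The usual proof of \eqref{eq:classical} bounds the Jacobian of the Gauss map by $H^{n-1}$ on the set where $E$ touches its convex hull. This has no fractional analogue, because $H_s^E$ is an operator of order $1+s<2$ and does not control the curvatures at any point. Moreover, for a nonconvex set, the distant parts of $E$ lower $H_s^E$ and may make it negative.

Our use of tangent balls resembles the rolling-disk argument with which Frank and Ivanisvili \cite{FI} solved the planar case of a problem of Maz'ya on the fractional perimeter. They compare a convex body with a tangent disk. As one of the two sets contains the other, the difference of their characteristic functions has a sign, and $H_s$ is bounded by the explicit value $c_sR^{-s}$. A nonlocal equation is thereby turned into inequalities between radii, which force the radius to be constant.

For a general set no such inclusion is available. We use instead balls that are tangent to $E$ at the level of potentials: at a given point outside $E$, the potentials of $E$ and of the ball agree to first order. The difference of the characteristic functions acquires a sign when it is multiplied by the quadratic polynomial that defines the ball, and tangency removes the unwanted terms. The result is a \emph{local} differential inequality, valid for every set, with equality for balls (Section~\ref{sec:balls}). We then solve the corresponding equation and build, from the tangent balls of the solution, a vector field with nonpositive divergence (Section~\ref{sec:local}). Comparing its flux near $\partial E$ with its flux at infinity gives \eqref{eq:main}, and in the case of equality the radius of the tangent balls is constant (Section~\ref{sec:proof}).

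Two ideas are borrowed from other work. The use of balls as extremal sets for three moments of a Riesz kernel appears in Tkachev's gradient estimates for potentials with bounded density \cite{Tkachev}. The vector field is modeled on the monotonicity formulas for harmonic functions of Colding \cite{Colding} and of Agostiniani, Fogagnolo and Mazzieri \cite{AM,AFM}; the latter authors used them to prove \eqref{eq:classical}. We also note that equations of the same form as our \eqref{eq:pde} are studied, for other purposes, in \cite{DS}.


\section{Tangent balls}\label{sec:balls}

Throughout the paper $E$ is as in Theorem \ref{thm:main}, $\nu$ is its outer unit normal and
\[
 \gamma:=\frac{n+s}{s} \,.
\]
For a nonempty open set $F\subset\R^n$ and $y\notin\overline F$ we put
\[
 V_F(y):=a_s\int_F\frac{\dd z}{|y-z|^{n+s}}
 \qquad\text{and}\qquad
 w_F(y):=V_F(y)^{-1/s} \,.
\]
The constant $a_s>0$ is chosen such that $w_F=\dist(\cdot,F)$ when $F$ is a half-space. The function $w_F$ is smooth outside $\overline F$, it decreases when $F$ increases, and it satisfies
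\begin{equation}\label{eq:wdist}
 w_F\geq c\,\dist(\cdot,F)
\end{equation}
with $c=c(n,s)>0$. If $F$ is bounded, then
\begin{equation}\label{eq:winfty}
 w_F(y)=(a_s|F|)^{-1/s}\,|y|^\gamma\,(1+o(1))
 \qquad\text{as}\ |y|\to\infty \,.
\end{equation}
By scaling, there is a smooth function $\Phi$ on $(1,\infty)$ such that, for every ball $B=B_R(z_0)$,
\begin{equation}\label{eq:wball}
 w_B(y)=R\,\Phi(|y-z_0|/R) \,.
\end{equation}
The aim of this section is a differential inequality for $w_E$ that is an equality for the functions \eqref{eq:wball}.


\subsection{The potential near the boundary}

We first show how $H_s^E$ can be read off from $w_E$.

\begin{lemma}\label{lem:boundary}
For $y\notin\overline E$, let $d:=\dist(y,E)$ and let $x\in\partial E$ be a point nearest to $y$. Then, uniformly as $d\to0$,
\[
 w_E(y)=d\,(1+o(1)) \,,\qquad
 \nabla w_E(y)=\nu(x)+o(1) \,,\qquad
 |\nabla w_E(y)|=1+k_sH_s^E(x)\,d^s+o(d^s) \,,
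\]
where $k_s:=(1+s)a_s/(2s)$. The level set of $w_E$ through $y$ has mean curvature $O(d^{\alpha-1})$ at $y$.
\end{lemma}

\begin{proof}
We write $\nu=\nu(x)$, so that $y=x+d\nu$, and we let $\Pi:=\{z:(z-x)\cdot\nu<0\}$. Since $E$ is of class $C^{1,\alpha}$, there is a $C$, independent of $x$, such that
\[
 E\Delta\Pi\subset\{z:\ |(z-x)\cdot\nu|\leq C|z-x|^{1+\alpha}\} \,.
\]
Hence $|(E\Delta\Pi)\cap B_\rho(x)|\leq C\rho^{n+\alpha}$ for all $\rho>0$. Moreover, $|x+\tau\nu-z|\geq c\,(|z-x|+\tau)$ for all $z\in E\Delta\Pi$ and all small $\tau>0$. Summing over dyadic annuli around $x$, we find that $Z:=V_E-V_\Pi$ satisfies
\[
 |D^jZ(x+\tau\nu)|\leq C\tau^{\alpha-s-j}\qquad\text{for}\ j=1,2 \,.
\]
By dominated convergence and $H_s^\Pi=0$, we have $Z(x+\tau\nu)\to-\frac{a_s}2H_s^E(x)$ as $\tau\to0$. Integrating the bound for $j=1$ in $\tau$ and inserting the explicit form of $V_\Pi$, we obtain
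\begin{align*}
 V_E(y)&=d^{-s}\big(1-\tfrac{a_s}2H_s^E(x)\,d^s+O(d^\alpha)\big) \,,\\
 \nabla V_E(y)&=-s\,d^{-1-s}\big(\nu+O(d^\alpha)\big) \,,\\
 D^2V_E(y)&=s(1+s)\,d^{-2-s}\big(\nu\otimes\nu+O(d^\alpha)\big) \,.
\end{align*}
Since $\nabla w_E=-s^{-1}V_E^{-1-1/s}\nabla V_E$, the first two lines give the three expansions. The trace of $D^2V_E(y)$ on the orthogonal complement of $\nabla V_E(y)$ is $O(d^{\alpha-2-s})$. Dividing by $|\nabla V_E(y)|$ gives the bound on the mean curvature.
\end{proof}

For the unit ball, the lemma says that, as $t\to1$,
\begin{equation}\label{eq:phione}
 \Phi(t)=(t-1)(1+o(1))
 \qquad\text{and}\qquad
 \Phi'(t)=1+k_sc_s(t-1)^s(1+o(1)) \,.
\end{equation}


\subsection{The potential of a ball}

The profile $\Phi$ will enter our computations through the two functions
\[
 b(t):=\frac{\Phi(t)}{t\,\Phi'(t)}
 \qquad\text{and}\qquad
 g(t):=\frac{\Phi(t)\,\Phi''(t)}{\Phi'(t)^2} \,.
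\]
We write $\asymp$ for two-sided bounds with positive constants.

\begin{lemma}\label{lem:ball}
The function $\Phi'$ is an increasing diffeomorphism of $(1,\infty)$ onto itself, and
\begin{equation}\label{eq:bg}
 0<b<\frac1\gamma \,,\qquad \frac{n-s}{s}\,b<g<1-b \,.
\end{equation}
As $t\to1$, we have $b\asymp t-1$ and $g\asymp(t-1)^s$. As $t\to\infty$, we have $b\to1/\gamma$ and $g\to1-1/\gamma$.
\end{lemma}

\begin{proof}
\emph{Step 1.}
For $a>n-2$ and $t>1$ let $I_a(t):=\int_{B_1}|te_1-z|^{-a}\dd z$. As a function of $1/t$, the product $t^aI_a(t)$ extends holomorphically to the unit disk. By Pizzetti's formula for means over balls, its odd Taylor coefficients vanish and its even ones are positive multiples of the values of $\Delta^j|y|^{-a}$ at $e_1$. Since $\Delta|y|^{-a}=a(a-n+2)|y|^{-a-2}$, we obtain
\begin{equation}\label{eq:series}
 I_a(t)=\sum_{j\geq0}\beta_j(a)\,t^{-a-2j}
 \qquad\text{with}\ \beta_j(a)>0 \,.
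\end{equation}
Let $v:=I_{n+s}$, so that $\Phi=(a_sv)^{-1/s}$, and set
\[
 \chi:=-t\,v'/v \,,\qquad \sigma:=-t\,\chi' \,.
\]
By \eqref{eq:series}, $\chi$ and $\sigma$ are the mean and the variance of $n+s+2j$ with respect to weights proportional to $\beta_j(n+s)\,t^{-2j}$. Thus $\chi>n+s$ and $\sigma>0$, and as $t\to\infty$ we have $\chi\to n+s$ and $\sigma\to0$. Now
\begin{equation}\label{eq:bgchi}
 b=\frac s\chi
 \qquad\text{and}\qquad
 g=1-(tb)'=1-b-\frac{s\sigma}{\chi^2} \,.
\end{equation}
This proves $0<b<1/\gamma$, $g<1-b$ and the assertions for $t\to\infty$.

\medskip

\emph{Step 2.}
The inversion in the sphere with center $te_1$ and radius $\sqrt{t^2-1}$ maps $B_1$ onto itself. Using it as a change of variables, we get $I_{n+s}(t)=(t^2-1)^{-s}I_{n-s}(t)$. Therefore
\[
 \chi=m+\chi_1 \,,
 \qquad\text{where}\quad
 m:=\frac{2st^2}{t^2-1}
 \quad\text{and}\quad
 \chi_1:=-\frac{t\,I_{n-s}'}{I_{n-s}} \,.
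\]
By \eqref{eq:series}, $\chi_1>n-s$. As $t\to1$, the function $I_{n-s}$ has a finite, positive limit, while the divergence theorem gives
\[
 -I_{n-s}'(t)=\int_{\Sph}\frac{z_1}{|te_1-z|^{n-s}}\dd\Haus(z)\asymp(t-1)^{s-1} \,.
\]
Thus $\chi_1\asymp(t-1)^{s-1}$ and $\chi\asymp(t-1)^{-1}$. In particular, $b\asymp t-1$.

\medskip

\emph{Step 3.}
Again by the divergence theorem, $\Delta_yV_{B_R}=R^{n-1}\partial_R(R^{1-n}\partial_RV_{B_R})$. Inserting $V_{B_R}(y)=a_sR^{-s}v(|y|/R)$ and writing $\mathcal D=t\,\frac{\mathrm d}{\mathrm dt}$, this becomes
\[
 t^{-2}\,\mathcal D(\mathcal D+n-2)v=(\mathcal D+s)(\mathcal D+n+s)v \,.
\]
Since $\mathcal Dv=-\chi v$, $\mathcal D^2v=(\chi^2+\sigma)v$ and $1-t^{-2}=2s/m$, it is equivalent to
\[
 s\big(\chi^2+\sigma-(n-2)\chi\big)=m\Big((1+s)\chi-\frac{s(n+s)}2\Big) \,.
\]
We use this to eliminate $\sigma$ from \eqref{eq:bgchi} and find
\[
 g\,\chi=(1+s)\chi_1-s(n-1)+\frac{s(n+s)}{2}\,\frac m\chi \,.
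\]
As $\chi_1>n-1$ and $0<m<\chi$, we conclude that $\chi_1<g\chi\leq C\chi_1$. This gives $g>(n-s)b/s$, as well as $g\asymp(t-1)^s$ for $t\to1$. In particular, $\Phi''>0$. Finally, $\Phi'\to1$ as $t\to1$ by \eqref{eq:phione}, and $\Phi'=\Phi/(tb)\to\infty$ as $t\to\infty$ by \eqref{eq:winfty}.
\end{proof}


\subsection{The tangent-ball argument}

Let $u$ be a positive $C^1$ function. At each point $y$ with $|\nabla u(y)|>1$, Lemma \ref{lem:ball} allows us to define
\begin{equation}\label{eq:tangent}
 t:=(\Phi')^{-1}(|\nabla u|) \,,\qquad
 R:=\frac{u}{\Phi(t)} \,,\qquad
 r:=tR \,,\qquad
 e:=\frac{\nabla u}{|\nabla u|} \,.
\end{equation}
We call $B:=B_R(y-re)$ the \emph{tangent ball} of $u$ at $y$. Since $t>1$, the point $y$ lies outside $\overline B$, and by \eqref{eq:wball},
\[
 w_B(y)=u(y)\qquad\text{and}\qquad\nabla w_B(y)=\nabla u(y) \,.
\]

We define $\Psi:[0,\infty)\to[0,\infty)$ by $\Psi:=0$ on $[0,1]$ and
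\[
 \Psi(\Phi'(t)):=\Phi(t)\Big(\Phi''(t)+\frac{n-1}t\,\Phi'(t)\Big)=\Phi'(t)^2\,\big(g(t)+(n-1)b(t)\big)
 \qquad\text{for}\ t>1 \,.
\]
By Lemma \ref{lem:ball}, $\Psi$ is continuous on $[0,\infty)$ and smooth on $(1,\infty)$, and
\begin{equation}\label{eq:psi}
 0\leq\Psi(P)\leq nP^2 \,,\qquad
 \lim_{P\to\infty}\frac{\Psi(P)}{P^2}=1+\frac{n-2}\gamma \,.
\end{equation}
The definition is made so that, for every ball $B$, the function $u=w_B$ solves
\begin{equation}\label{eq:pde}
 u\,\Delta u=\Psi(|\nabla u|) \,.
\end{equation}
Every other set gives a supersolution.

\begin{proposition}\label{prop:super}
We have $w_E\,\Delta w_E\leq\Psi(|\nabla w_E|)$ in $\R^n\setminus\overline E$.
\end{proposition}

\begin{proof}
After a translation, the point under consideration is $y=0$. For any nonempty open set $F$ with $0\notin\overline F$,
\[
 \nabla V_F(0)=a_s(n+s)\int_F\frac{z\dd z}{|z|^{n+s+2}} \,,\qquad
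 \Delta V_F(0)=a_s(n+s)(s+2)\int_F\frac{\dd z}{|z|^{n+s+2}}
\]
and
\begin{equation}\label{eq:wV}
 w_F\,\Delta w_F=s^{-1}V_F^{-2-2/s}\Big(\big(1+\tfrac1s\big)|\nabla V_F|^2-V_F\,\Delta V_F\Big) \,.
\end{equation}

Assume first that $|\nabla w_E(0)|>1$, and let $B=B_R(z_0)$ be the tangent ball of $w_E$ at $0$. Then $V_B(0)=V_E(0)$ and $\nabla V_B(0)=\nabla V_E(0)$. For every $z\in\R^n$ we have
\[
 \big(\mathbf1_E(z)-\mathbf1_B(z)\big)\big(|z|^2-2z_0\cdot z+|z_0|^2-R^2\big)\geq0 \,,
\]
because both factors are nonpositive in $B$ and nonnegative outside. We integrate this inequality against $|z|^{-n-s-2}$. The terms with $|z|^2$ and with $z_0\cdot z$ vanish by tangency. Since $|z_0|>R$, we are left with $\Delta V_E(0)\geq\Delta V_B(0)$. By \eqref{eq:wV}, at the origin,
\[
 w_E\,\Delta w_E\leq w_B\,\Delta w_B=\Psi(|\nabla w_B|)=\Psi(|\nabla w_E|) \,.
\]

Next, assume that $0<|\nabla w_E(0)|\leq1$. Choose the half-space $\Pi=\{z:\xi\cdot z>1\}$ for which $\nabla V_\Pi(0)=\nabla V_E(0)$. Integrating $(\mathbf1_E-\mathbf1_\Pi)(1-\xi\cdot z)\geq0$ as before, we obtain $\Delta V_E(0)\geq\Delta V_\Pi(0)>0$. Moreover, $|\nabla w_E(0)|\leq1=|\nabla w_\Pi(0)|$ means that $V_E(0)\geq V_\Pi(0)$. Thus \eqref{eq:wV} gives $\Delta w_E(0)\leq0$, since $\Delta w_\Pi=0$.

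Finally, if $\nabla w_E(0)=0$, then $\Delta w_E(0)<0$ directly by \eqref{eq:wV}.
\end{proof}


\section{The local equation}\label{sec:local}

The computation at the end of this section needs a solution of \eqref{eq:pde}, rather than a supersolution. We therefore construct one that lies below $w_E$.

\subsection{Existence of a solution}\label{sec:existence}

For $\eps>0$ let
\[
 \Omega_\eps:=\{y\notin\overline E:\ w_E(y)>\eps\}
 \qquad\text{and}\qquad
 \Sigma_\eps:=\{y\notin\overline E:\ w_E(y)=\eps\} \,.
\]
We only consider small $\eps$. Then, by \eqref{eq:wdist} and Lemma \ref{lem:boundary}, $\Sigma_\eps$ is a smooth compact hypersurface and $\Sigma_\eps=\partial\Omega_\eps$.

We use two lower barriers that do not depend on $\eps$. The first is $w_{B^*}$, where $B^*$ is a fixed ball containing $E$. We extend it by zero to $\overline{B^*}$. By inclusion, $w_{B^*}\leq w_E$.

For the second, let $\Omega$ be the unbounded component of $\R^n\setminus\overline E$. Let $G$ be a positive harmonic function in $\Omega$ that vanishes on $\partial\Omega$ and is bounded if $n\geq3$ and of logarithmic growth if $n=2$. We extend it by zero outside $\Omega$. Since $\partial\Omega$ is $C^{1,\alpha}$, the gradient of $G$ is bounded \cite[Section 8.11]{GT}. In view of \eqref{eq:wdist}, after multiplying $G$ by a small constant we have $|\nabla G|\leq1$ and $G\leq w_E$. In particular, $G$ solves \eqref{eq:pde} in $\Omega$. So does every positive constant.

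\begin{proposition}\label{prop:existence}
Equation \eqref{eq:pde} has a solution $u_\eps$ in $\Omega_\eps$ that belongs to $W^{2,\ell}_{\rm loc}(\overline{\Omega_\eps})$ for all $\ell<\infty$ and satisfies
\begin{equation}\label{eq:barriers}
 \max\{\eps,G,w_{B^*}\}\leq u_\eps\leq w_E
 \qquad\text{in}\ \overline{\Omega_\eps} \,.
\end{equation}
It is $C^1$ in $\overline{\Omega_\eps}$, and it is smooth, up to the boundary, on $U_\eps:=\{y\in\overline{\Omega_\eps}:|\nabla u_\eps(y)|>1\}$.
\end{proposition}

The proof relies on the following classical estimate for scalar equations with quadratic growth in the gradient \cite[Chapter 4]{LU}.

\begin{lemma}\label{lem:LU}
Let $D\subset\R^n$ be a bounded smooth open set. Let $u$ belong to $W^{2,\ell}(D)$ for all $\ell<\infty$ and satisfy $|u|\leq C_0$ and $|\Delta u|\leq C_0(1+|\nabla u|^2)$. Suppose that $u$ agrees with a smooth function on a relatively open, possibly empty, set $\Gamma\subset\partial D$. Then on every compact subset of $D\cup\Gamma$ the gradient of $u$ is bounded by a constant that depends only on this subset, on $C_0$, $D$ and $\Gamma$, and on the boundary values on $\Gamma$.
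\end{lemma}

Once the gradient is bounded, linear theory gives local bounds in $W^{2,\ell}$ for all $\ell<\infty$, and hence local compactness in $C^1$.

\begin{proof}[Proof of Proposition \ref{prop:existence}]
\emph{Step 1.}
Denote the left side of \eqref{eq:barriers} by $\underline u$, and put $Tu:=\max\{\underline u,\min\{u,w_E\}\}$. Let $L$ be large and $D:=\Omega_\eps\cap B_L$. Let $M\geq1$ be an upper bound for $|\nabla w_E|$ and $|\nabla w_{B^*}|$ in $D$. We consider the problem
\begin{equation}\label{eq:truncated}
 \Delta u-u=\frac{\Psi(\min\{|\nabla u|,M\})}{Tu}-Tu\quad\text{in}\ D \,,
 \qquad u=w_E\quad\text{on}\ \partial D \,.
\end{equation}
The right side is a continuous map from $C^1(\overline D)$ to $C(\overline D)$ with bounded range. By $W^{2,\ell}$ estimates and Schauder's fixed point theorem, \eqref{eq:truncated} has a solution $u$ that lies in $W^{2,\ell}(D)$ for all $\ell<\infty$. Its Laplacian is continuous.

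\medskip

\emph{Step 2.}
We claim that $\underline u\leq u\leq w_E$. Suppose that $u-w_E$ has a positive maximum. It is attained at an interior point, where $Tu=w_E$ and $\nabla u=\nabla w_E$. By Proposition \ref{prop:super}, $\Delta(u-w_E)\geq u-w_E>0$ at this point. Then $\Delta(u-w_E)>0$ nearby, which contradicts the maximum principle.

Suppose that $u-\underline u$ has a negative minimum, attained at $y_0\in D$. Let $\phi$ be one of the functions $\eps$, $G$, $w_{B^*}$ for which $\phi(y_0)=\underline u(y_0)$. Since $\phi(y_0)>0$, it is a smooth solution of \eqref{eq:pde} near $y_0$. The function $u-\phi$ has a minimum at $y_0$, and $\Delta(u-\phi)=u-\phi<0$ at this point. This is again a contradiction.

\medskip

\emph{Step 3.}
Thus $Tu=u$, and \eqref{eq:psi} gives $|\Delta u|\leq n\eps^{-1}|\nabla u|^2$. By Lemma \ref{lem:LU} with $\Gamma=\partial D$, the gradient of $u$ is bounded independently of $M$. For large $M$, therefore, $u$ solves \eqref{eq:pde} in $D$. The same lemma, applied on fixed bounded parts of $\Omega_\eps$ with $\Gamma=\Sigma_\eps$, gives local bounds that are independent of $L$. Letting $L\to\infty$ along a sequence, we obtain $u_\eps$. Since $\Psi$ is smooth on $(1,\infty)$, smoothness on $U_\eps$ follows from Schauder theory.
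\end{proof}


\subsection{The behavior at infinity}

\begin{proposition}\label{prop:infinity}
For each $\eps$ there are a constant $\Lambda>0$ and a sequence $\lambda_j\to\infty$ such that $\lambda_j^{-\gamma}u_\eps(\lambda_jy)\to\Lambda|y|^\gamma$ in $C^1_{\rm loc}(\R^n\setminus\{0\})$ and in $W^{2,2}_{\rm loc}(\R^n\setminus\{0\})$.
\end{proposition}

\begin{proof}
Let $u^\lambda(y):=\lambda^{-\gamma}u_\eps(\lambda y)$. By \eqref{eq:winfty} and \eqref{eq:barriers}, we have $u^\lambda\asymp|y|^\gamma$ for $|y|\geq C/\lambda$, uniformly in $\lambda$. Moreover,
\[
 u^\lambda\,\Delta u^\lambda=\lambda^{2-2\gamma}\,\Psi\big(\lambda^{\gamma-1}|\nabla u^\lambda|\big) \,.
\]
By \eqref{eq:psi} and Lemma \ref{lem:LU}, a sequence $u^{\lambda_j}$ converges in $C^1_{\rm loc}(\R^n\setminus\{0\})$ to a function $u^\infty\asymp|y|^\gamma$. By \eqref{eq:psi} again, the Laplacians converge locally uniformly. So the convergence also holds in $W^{2,2}_{\rm loc}$, and
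\[
 u^\infty\Delta u^\infty=\Big(1+\frac{n-2}\gamma\Big)|\nabla u^\infty|^2 \,.
\]
If $n\geq3$, this says that $(u^\infty)^{-(n-2)/\gamma}$ is harmonic. That function is comparable to $|y|^{2-n}$, so its Kelvin transform is bounded and harmonic in $\R^n\setminus\{0\}$, and therefore constant. If $n=2$, then $\log u^\infty-\gamma\log|y|$ is bounded and harmonic in $\R^2\setminus\{0\}$, and therefore constant. In both cases $u^\infty=\Lambda|y|^\gamma$.
\end{proof}


\subsection{A vector field with nonpositive divergence}

We introduce the functions
\[
 q:=(n-1)(1-b)-g
 \qquad\text{and}\qquad
 \varphi(t):=1-\exp\Big(-\int_1^t\frac{q(\tau)}{\tau\,g(\tau)}\dd\tau\Big) \,.
\]
By Lemma \ref{lem:ball}, $q$ is positive and tends to $n-1$ as $t\to1$. The integral converges because $g\asymp(t-1)^s$ and $s<1$. Thus
\begin{equation}\label{eq:varphi}
 0<\varphi<1 \,,\qquad
 t\,g\,\varphi'=q\,(1-\varphi)>0 \,,\qquad
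 \varphi\asymp(t-1)^{1-s}\quad\text{as}\ t\to1 \,.
\end{equation}

Let $u$ be a smooth positive solution of \eqref{eq:pde} with $|\nabla u|>1$, and let $t,R,r,e$ be the functions in \eqref{eq:tangent}. From now on $b$, $g$, $q$ and $\varphi$ are evaluated at $t$. We set
\begin{equation}\label{eq:Y}
 f:=\log R
 \qquad\text{and}\qquad
 Y:=r^{1-n}\,e+r^{2-n}\,\varphi\,g\,\nabla f \,.
\end{equation}
If $u=w_B$ for a ball $B$ with center $z_0$, then $Y=(y-z_0)/|y-z_0|^n$, which has vanishing divergence. In general, let $A$ be the second fundamental form of the level sets of $u$, let $h:=\diver e$ be its trace and let $A^\circ$ be its trace-free part.

\begin{proposition}\label{prop:div}
We have
\begin{equation}\label{eq:geometric}
 g\,\nabla f=h\,e-(e\cdot\nabla)e-\frac{n-1}r\,e
\end{equation}
and
\begin{equation}\label{eq:div}
 \diver Y\leq-r^{2-n}\big(t\,b\,g\,\varphi'\,|\nabla f|^2+\varphi\,|A^\circ|^2\big)\leq0 \,.
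\end{equation}
If $\diver Y$ vanishes on a connected open set, then $u$ has the same tangent ball at all points of this set.
\end{proposition}

\begin{proof}
\emph{Step 1.}
We abbreviate $f_e:=e\cdot\nabla f$. By \eqref{eq:tangent},
\begin{equation}\label{eq:r}
 r=\frac{u}{b\,|\nabla u|} \,,
\end{equation}
that is, $\nabla\log u=e/(br)$. On the other hand, $u=R\,\Phi(t)$ gives $\nabla\log u=\nabla f+b^{-1}\nabla\log t$. Using also $r=tR$, $|\nabla u|=\Phi'(t)$ and $t\Phi''/\Phi'=g/b$, we obtain
\begin{equation}\label{eq:gradients}
 \nabla\log t=\frac er-b\,\nabla f \,,\qquad
 \nabla\log r=\frac er+(1-b)\nabla f \,,\qquad
 \nabla\log|\nabla u|=\frac gb\,\frac er-g\,\nabla f \,.
\end{equation}
By \eqref{eq:r}, equation \eqref{eq:pde} reads $\Delta u/|\nabla u|=(g/b+n-1)/r$. Hence
\begin{equation}\label{eq:h}
 h=\frac{\Delta u}{|\nabla u|}-e\cdot\nabla\log|\nabla u|=\frac{n-1}r+g\,f_e \,.
\end{equation}
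The vector $(e\cdot\nabla)e$ is the part of $\nabla\log|\nabla u|$ orthogonal to $e$, so
\begin{equation}\label{eq:ee}
 (e\cdot\nabla)e=-g\,(\nabla f-f_e\,e) \,.
\end{equation}
The last two equations give \eqref{eq:geometric}.

\medskip

\emph{Step 2.}
The unit normal field of the level sets satisfies
\[
 \diver\big(h\,e-(e\cdot\nabla)e\big)=h^2-\sum_{i,k}\partial_ie_k\,\partial_ke_i=h^2-|A|^2=\frac{n-2}{n-1}\,h^2-|A^\circ|^2 \,.
\]
From \eqref{eq:gradients} and \eqref{eq:h} we get
\[
 \diver\frac er=\frac{n-2}{r^2}+\frac{g-(1-b)}r\,f_e
 \qquad\text{and}\qquad
 \diver(r^{1-n}e)=-r^{1-n}\,q\,f_e \,.
\]
Taking the divergence of \eqref{eq:geometric} and inserting \eqref{eq:h}, we arrive at
\[
 \diver(g\,\nabla f)=\frac{q+(n-2)g}{r}\,f_e+\frac{n-2}{n-1}\,g^2f_e^2-|A^\circ|^2 \,.
\]
Moreover, by \eqref{eq:gradients},
\[
 r^{n-2}\,\nabla(r^{2-n}\varphi)=\big(t\varphi'-(n-2)\varphi\big)\frac er-\big(tb\varphi'+(n-2)(1-b)\varphi\big)\nabla f \,.
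\]
Combining these formulas, we find
\begin{align*}
 r^{n-2}\diver Y&=\frac{tg\varphi'-q(1-\varphi)}{r}\,f_e-g\,\big(tb\varphi'+(n-2)(1-b)\varphi\big)|\nabla f|^2\\
 &\quad+\frac{n-2}{n-1}\,\varphi\,g^2f_e^2-\varphi\,|A^\circ|^2 \,.
\end{align*}
By \eqref{eq:bg} we have $g^2f_e^2\leq g\,(1-b)|\nabla f|^2$, and therefore
\begin{equation}\label{eq:divgeneral}
 r^{n-2}\diver Y\leq\frac{tg\varphi'-q(1-\varphi)}{r}\,f_e
 -g\Big(tb\varphi'+\frac{(n-2)^2}{n-1}(1-b)\varphi\Big)|\nabla f|^2-\varphi\,|A^\circ|^2 \,.
\end{equation}
So far we have used only that $\varphi$ is smooth and nonnegative. For our choice of $\varphi$ the first term on the right side vanishes by \eqref{eq:varphi}, and \eqref{eq:div} follows.

\medskip

\emph{Step 3.}
If $\diver Y=0$, then $\nabla f=0$ and $A^\circ=0$ by \eqref{eq:div}. So the radius $R$ is constant. By \eqref{eq:gradients}, \eqref{eq:h} and \eqref{eq:ee}, we have $\nabla r=e$ and $De=r^{-1}(I-e\otimes e)$. Thus $D(re)=I$, and the center $y-re$ is constant as well.
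\end{proof}


\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We put
\[
 \mu(x):=\big(H_s^E(x)_+/c_s\big)^{1/s}\qquad\text{for}\ x\in\partial E \,.
\]
Where $\mu$ is positive, $1/\mu(x)$ is the radius of the ball whose fractional mean curvature is $H_s^E(x)$. Inequality \eqref{eq:main} says that $\int_{\partial E}\mu^{n-1}\dd\Haus\geq|\Sph|$.

\subsection{The inequality}

Let $Y_\eps$ be the vector field \eqref{eq:Y} associated with $u_\eps$ on $U_\eps$. The following proposition contains \eqref{eq:main}, together with a remainder term.

\begin{proposition}\label{prop:remainder}
We have
\[
 |\Sph|+\limsup_{\eps\to0}\int_{U_\eps}|\diver Y_\eps|\dd y\leq\int_{\partial E}\mu^{n-1}\dd\Haus \,.
\]
\end{proposition}

\begin{proof}
\emph{Step 1.}
We fix $\eps$, write $Y=Y_\eps$ and compute the flux at infinity. Let $\lambda_j$ be as in Proposition~\ref{prop:infinity}. Locally uniformly in $y\neq0$, we have $|\nabla u_\eps(\lambda_jy)|\to\infty$. Hence $t(\lambda_jy)\to\infty$ and $b\to1/\gamma$, and by \eqref{eq:r},
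\[
 \lambda_j^{-1}r(\lambda_jy)\to|y|
 \qquad\text{and}\qquad
 e(\lambda_jy)\to y/|y| \,.
\]
The right side of \eqref{eq:geometric} vanishes for $e=y/|y|$ and $r=|y|$. So the convergence in $W^{2,2}_{\rm loc}$ implies that $\lambda_j(g\nabla f)(\lambda_jy)\to0$ in $L^2_{\rm loc}(\R^n\setminus\{0\})$. Since $0<\varphi<1$, it follows that $\lambda_j^{n-1}Y(\lambda_jy)\to y/|y|^n$ in the same space.

Let $\zeta\in C_c^\infty(B_2)$ satisfy $0\leq\zeta\leq1$ and $\zeta=1$ on $B_1$, and put $\zeta_j:=\zeta(\cdot/\lambda_j)$. Then
\begin{equation}\label{eq:fluxinfty}
 -\int Y\cdot\nabla\zeta_j\dd y\ \to\ -\int\frac{y}{|y|^n}\cdot\nabla\zeta\dd y=|\Sph| \,.
\end{equation}

\medskip

\emph{Step 2.}
We show that
\begin{equation}\label{eq:flux}
 |\Sph|+\int_{U_\eps}|\diver Y|\dd y\leq\int_{\Sigma_\eps\cap U_\eps}(Y\cdot e)_+\dd\Haus \,.
\end{equation}
The point is that no flux is gained across the set where $|\nabla u_\eps|=1$. For small $\delta>0$, let $\eta$ be a smooth function with $\eta=0$ on $(-\infty,1+\delta]$, $\eta=1$ on $[1+2\delta,\infty)$ and $0\leq\eta'\leq2/\delta$. Extended by zero, the field $\zeta_j\,\eta(t)\,Y$ is smooth and compactly supported in $\overline{\Omega_\eps}$. Since $u_\eps\geq\eps$, with equality on $\Sigma_\eps$, the vector $e$ is the inner unit normal of $\Omega_\eps$ on $\Sigma_\eps\cap U_\eps$. For large $j$ we have $\zeta_j=1$ on $\Sigma_\eps$ and $\eta(t)=1$ on the support of $\nabla\zeta_j$. The divergence theorem and \eqref{eq:div} give
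\begin{equation}\label{eq:gauss}
 \int_{\Sigma_\eps}\eta(t)\,Y\cdot e\dd\Haus
 =\int\zeta_j\,\eta(t)\,|\diver Y|\dd y-\int Y\cdot\nabla\zeta_j\dd y-\int\zeta_j\,\eta'(t)\,Y\cdot\nabla t\dd y \,.
\end{equation}
To bound the last integral we use \eqref{eq:gradients} and complete a square:
\[
 r^n\,Y\cdot\nabla\log t=(e+\varphi g\,r\nabla f)\cdot(e-b\,r\nabla f)\leq1+\frac{(\varphi g-b)^2}{4\,\varphi g\,b} \,.
\]
The right side is bounded as $t\to1$, because $\varphi g\asymp t-1\asymp b$. Moreover, $1/r=\Phi(t)/(t\,u_\eps)\leq C\delta/\eps$ where $\eta'(t)\neq0$. Thus
\[
 \eta'(t)\,Y\cdot\nabla t\leq C\eps^{-n}\delta^{n-1} \,.
\]
In \eqref{eq:gauss} we now let first $\delta\to0$ and then $j\to\infty$. By Fatou's lemma and \eqref{eq:fluxinfty}, we obtain \eqref{eq:flux}.

\medskip

\emph{Step 3.}
We estimate the right side of \eqref{eq:flux} as $\eps\to0$. Let $y\in\Sigma_\eps\cap U_\eps$ and let $x\in\partial E$ be a point nearest to $y$. All error terms below are uniform in $y$. By \eqref{eq:barriers}, $\eps\leq u_\eps\leq w_E$ with equality on $\Sigma_\eps$, so $|\nabla u_\eps(y)|\leq|\nabla w_E(y)|$. Lemma \ref{lem:boundary} therefore gives
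\[
 \Phi'(t)\leq1+k_sH_s^E(x)\,\eps^s+o(\eps^s) \,.
\]
Hence $t\to1$, and a comparison with \eqref{eq:phione} shows that $t-1\leq(\mu(x)+o(1))\,\eps$. Consequently,
\[
 \frac1r=\frac{\Phi(t)}{t\,\eps}\leq\mu(x)+o(1)
 \qquad\text{and}\qquad
 \varphi\leq C\eps^{1-s} \,.
\]
The hypersurface $\Sigma_\eps$ is a level set of both $u_\eps$ and $w_E$, so $|h|\leq C\eps^{\alpha-1}$ by Lemma \ref{lem:boundary}. Using \eqref{eq:h}, we conclude that
\begin{equation}\label{eq:inner}
 Y\cdot e=r^{1-n}+r^{2-n}\varphi\Big(h-\frac{n-1}r\Big)\leq r^{1-n}+C\eps^{\alpha-s}\,r^{2-n}\leq\mu(x)^{n-1}+o(1) \,.
\end{equation}

We extend $\mu$ continuously to $\R^n$. It remains to see that the areas of the $\Sigma_\eps$ stay bounded and that $\int_{\Sigma_\eps}\mu^{n-1}\dd\Haus\to\int_{\partial E}\mu^{n-1}\dd\Haus$. For every smooth vector field $X$, the divergence theorem gives
\[
 \int_{\Sigma_\eps}X\cdot\frac{\nabla w_E}{|\nabla w_E|}\dd\Haus\ \to\ \int_{\partial E}X\cdot\nu\dd\Haus \,.
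\]
By Lemma \ref{lem:boundary}, the normals converge uniformly. So the first assertion follows by choosing $X$ uniformly close to $\nu$ on $\partial E$, and the second by choosing $X$ uniformly close to $\mu^{n-1}\nu$. Together with \eqref{eq:flux} and \eqref{eq:inner}, this proves the proposition.
\end{proof}


\subsection{The cases of equality}\label{sec:equality}

Balls clearly give equality in \eqref{eq:main}. Conversely, assume that equality holds for $E$. By Proposition~\ref{prop:remainder},
\begin{equation}\label{eq:zero}
 \int_{U_\eps}|\diver Y_\eps|\dd y\to0\qquad\text{as}\ \eps\to0 \,.
\end{equation}
Recall that $\Omega$ is the unbounded component of $\R^n\setminus\overline E$. On compact subsets of $\Omega$, the functions $u_\eps$ lie between the positive functions $G$ and $w_E$. By Lemma \ref{lem:LU}, a sequence of them converges in $C^1_{\rm loc}(\Omega)$ to a solution $u$ of \eqref{eq:pde} with
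\[
 0<\max\{G,w_{B^*}\}\leq u\leq w_E\qquad\text{in}\ \Omega \,.
\]
The open set $U:=\{y\in\Omega:|\nabla u(y)|>1\}$ is nonempty, because $u$ grows faster than linearly. By Schauder estimates the convergence is smooth on compact subsets of $U$. So \eqref{eq:zero} implies that the field $Y$ of $u$ has vanishing divergence in $U$. Let $U_0$ be a component of $U$. By Proposition \ref{prop:div}, there is a ball $B$ such that
\[
 U_0\subset\R^n\setminus\overline B
 \qquad\text{and}\qquad
 u=w_B\quad\text{in}\ U_0 \,.
\]

We claim that $U_0=\R^n\setminus\overline B$. As the latter set is connected, it suffices to show that $U_0$ is relatively closed in it. Let $y_k\in U_0$ converge to $y\notin\overline B$. Then $w_E(y_k)\geq w_B(y_k)\to w_B(y)>0$. Since $w_E$ tends to zero at $\partial E$, it follows that $y\in\Omega$. Moreover, $|\nabla u(y)|=|\nabla w_B(y)|>1$. Thus $y\in U_0$, as claimed.

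In particular, $E\subset B$. The function $u$ is continuous and positive in $\Omega$, whereas $w_B$ tends to zero at $\partial B$. So no point of $\partial B$ lies in $\Omega$, and therefore $\partial B\subset\partial E$. Now the inclusion $E\subset B$ gives, for all $x\in\partial B$,
\[
 H_s^E(x)=H_s^B(x)+2\int_{B\setminus E}\frac{\dd z}{|x-z|^{n+s}} \,.
\]
If $B\setminus E$ had positive measure, then the integral over $\partial B$ alone would exceed the right side of \eqref{eq:main}. Hence $|B\setminus E|=0$ and, since $E$ is of class $C^1$, we have $E=B$. The proof of Theorem \ref{thm:main} is complete.


\subsection{Additional remark}\label{sec:additional}

For $n\geq3$ we discarded a negative term when passing from \eqref{eq:divgeneral} to \eqref{eq:div}. Keeping it, one can go below the critical exponent.

\begin{theorem}\label{thm:volume}
Let $n\geq3$, let $E$ be as in Theorem \ref{thm:main} and let $E^*$ be a ball with $|E^*|=|E|$. If
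\[
 p=\frac{n-1-\theta}s
 \qquad\text{with}\qquad
 0<\theta\leq\frac{(n-2)^2}{n-1}\,\frac{n-s}{n+s} \,,
\]
then
\[
 \int_{\partial E}\big(H_s^E\big)_+^p\dd\Haus\geq\int_{\partial E^*}\big(H_s^{E^*}\big)^p\dd\Haus \,,
\]
and the inequality is strict unless $E$ is a ball.
\end{theorem}

\begin{proof}
\emph{Step 1.}
By \eqref{eq:bg}, we have $1-b>n/(n+s)$ and $q>(n-2)(1-b)>\theta$. We replace $\varphi$ by
\[
 \varphi(t):=\int_1^t\frac{q(\tau)-\theta}{\tau\,g(\tau)}\,\exp\Big(-\int_\tau^t\frac{q(\tau')}{\tau'g(\tau')}\dd\tau'\Big)\dd\tau \,.
\]
This function still satisfies $0<\varphi<1$, as well as $\varphi\asymp(t-1)^{1-s}$ for $t\to1$, and it solves
\[
 tg\varphi'=q(1-\varphi)-\theta=(q-\theta)(1-\varphi)-\theta\varphi \,.
\]
We define $Y$ by \eqref{eq:Y} with this $\varphi$ and consider the field $R^\theta Y$. Its divergence is $R^\theta(\diver Y+\theta\,Y\cdot\nabla f)$, and $r^{n-2}\,Y\cdot\nabla f=f_e/r+\varphi g|\nabla f|^2$. When we insert \eqref{eq:divgeneral}, the terms linear in $f_e$ cancel and we get
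\[
 r^{n-2}R^{-\theta}\diver(R^\theta Y)\leq-g\Big(tb\varphi'+\frac{(n-2)^2}{n-1}(1-b)\varphi-\theta\varphi\Big)|\nabla f|^2-\varphi\,|A^\circ|^2 \,.
\]
By \eqref{eq:bg}, we have $tb\varphi'>-\theta\varphi\,b/g>-\theta\varphi\,s/(n-s)$. So the expression in the large parentheses is strictly greater than
\[
 \Big(\frac{(n-2)^2}{n-1}\,\frac{n}{n+s}-\frac{n\,\theta}{n-s}\Big)\varphi\geq0 \,.
\]
Thus $\diver(R^\theta Y)\leq0$, and equality forces $\nabla f=0$ and $A^\circ=0$.

\medskip

\emph{Step 2.}
We repeat the proof of Proposition \ref{prop:remainder} with $R^\theta Y$ in place of $Y$. Let $R_*$ be the radius of $E^*$.

At infinity, \eqref{eq:winfty} gives
\[
 u_\eps=R\,\Phi(r/R)=(a_s|B_R|)^{-1/s}\,r^\gamma\,(1+o(1)) \,.
\]
Therefore $R(\lambda_jy)$ converges locally uniformly to the number $R_\infty$ defined by $(a_s|B_{R_\infty}|)^{-1/s}=\Lambda$. Since $u_\eps\leq w_E$, we have $\Lambda\leq(a_s|E|)^{-1/s}$, that is, $R_\infty\geq R_*$. The limit in \eqref{eq:fluxinfty} is thus at least $R_*^\theta\,|\Sph|$.

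In the two remaining estimates we use $R\leq r$ and $\theta<n-2$. The error from the cutoff $\eta$ is now $O(\delta^{n-1-\theta})$, which tends to zero. Inequality \eqref{eq:inner} becomes
\[
 R^\theta\,Y\cdot e\leq r^{\theta+1-n}+C\eps^{\alpha-s}\,r^{\theta+2-n}\leq\mu(x)^{n-1-\theta}+o(1) \,.
\]
We conclude that
\[
 R_*^\theta\,|\Sph|+\limsup_{\eps\to0}\int_{U_\eps}|\diver(R^\theta Y_\eps)|\dd y\leq\int_{\partial E}\mu^{n-1-\theta}\dd\Haus \,,
\]
which contains the claimed inequality.

In the case of equality, the argument of Subsection \ref{sec:equality} yields a ball $B\supset E$ with $\partial B\subset\partial E$. If $\rho$ is its radius, then $\mu\geq1/\rho$ on $\partial B$, and so $\rho^\theta\leq R_*^\theta$. Thus $|B|\leq|E|$, and $E=B$.
\end{proof}

We do not claim that the range of exponents in Theorem \ref{thm:volume} is optimal.


\end{document}
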